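\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ko}{\mathbf{k}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Rn}{R^{\mathrm{norm}}}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator*{\Res}{Res}

\title[Denominators between simple modules]{The denominators of normalized $R$-matrices between arbitrary simple modules}
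\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quantum affine algebra, normalized $R$-matrix, $(q,t)$-character}
\subjclass[2020]{17B37, 81R50, 16T25}

\begin{document}

\begin{abstract}
We determine the denominator of the normalized $R$-matrix between any two finite dimensional simple modules over a quantum affine algebra of untwisted simply-laced type or of twisted type. The order of each pole is the top degree in $t$ of a product of $(q,t)$-characters, expanded in the basis of simple modules. In every affine type, we show that the denominator is that of one explicit diagonal entry of the $R$-matrix. This gives a formula in terms of ordinary $q$-characters whenever one of the two modules is real.
\end{abstract}

\maketitle

\section*{Introduction}

Let $U=U_q'(\g)$ be a quantum affine algebra over $\ko=\overline{\C(q)}$. All modules are finite dimensional and integrable. For simple modules $M$ and $N$, the normalized $R$-matrix $M\otimes N_z\to N_z\otimes M$ is rational in $z$. Its denominator $d_{M,N}(z)$ controls the structure of $M\otimes N$ and is the input of the quantum affine Schur--Weyl duality functors. Write $\oo(M,N)$ for its order of vanishing at $z=1$, so that
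\[
d_{M,N}(z)=\prod_{a\in\ko^\times}(z-a)^{\oo(M,N_a)} .
\]

Oh \cite{Oh} computed $d_{M,N}$ for fundamental modules of types $A_{2n-1}^{(2)}$, $A_{2n}^{(2)}$, $B_n^{(1)}$ and $D_{n+1}^{(2)}$. Exceptional types and uniform formulas followed in \cite{OS19,Fuj22,FO}. Most Kirillov--Reshetikhin modules of classical type were treated in \cite{OS25}, where the case of all simple modules is posed as a major open problem.

The most general earlier result known to us is due to Cao, Fujita and Murakami. Let $m_M$ and $m_M^-$ be the highest and lowest monomials of the $q$-character $\chi_q(M)$, and let $u_{i,c}(m)$ be the exponent of $Y_{i,c}$ in a monomial $m$. Put
\[
\langle A_{i,c},m\rangle=u_{i,cq_i}(m)-u_{i,cq_i^{-1}}(m),
\qquad
F(M,N)=\max_{m\in\chi_q(M)}\langle m_M/m,\ m_N\rangle ,
\]
where $\langle\ ,\ \rangle$ is extended additively to products of the $A_{i,c}$.

\medskip\noindent
\textbf{Theorem} \cite{CFM} For simple modules $M,N$ in the Hernandez--Leclerc category, $\oo(M,N)\ge F(M,N)$. Equality holds if $M$ or $N$ is reachable, that is, corresponds to a cluster monomial.
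\medskip

This settles all Kirillov--Reshetikhin modules. A reachable module is \emph{real}, meaning that its tensor square is simple. The converse is a conjecture, and non-real simple modules exist \cite{Lec}. For two non-reachable modules the theorem gives only a lower bound.

Our main results hold for arbitrary simple modules $M$ and $N$.
\begin{enumerate}
\item[(a)] Let $\g$ be of type $A_n^{(1)}$, $D_n^{(1)}$ or $E_{6,7,8}^{(1)}$. Expand the product of $(q,t)$-characters as $\chi_{q,t}(M)*\chi_{q,t}(N)=\sum_Lc_L(t)\chi_{q,t}(L)$, normalized so that $c_{L(m_Mm_N)}=1$. Then
\[
\oo(M,N)=\max_L\ \deg c_L(t).
\]
More precisely, the $c_L(t)$ give all elementary divisors of the $R$-matrix at $z=1$ (Theorem \ref{thm:ADE}).
\item[(b)] In twisted type, $\oo(M,N)$ equals the pole order for the corresponding pair of modules of untwisted simply-laced type (Theorem \ref{thm:fold}).
\item[(c)] In every type (Theorem \ref{thm:real}),
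\[
\oo(M,N)=\begin{cases}F(M,N)&\text{if $N$ is real,}\\
\max_{m\in\chi_q(N)}\langle m/m_N^-,\ m_M^-\rangle&\text{if $M$ is real.}\end{cases}
\]
\item[(d)] In every type, $d_{M,N}(z)$ is the denominator of an explicit operator on $M$ which depends on $N$ only through its Drinfeld polynomials (Theorem \ref{thm:diag}).
\end{enumerate}
Nakajima's algorithm \cite{Nak04} computes $(q,t)$-characters. Hence (a) and (b) solve the problem in all types except $B_n^{(1)}$, $C_n^{(1)}$, $F_4^{(1)}$ and $G_2^{(1)}$. In these four types we obtain a formula in terms of characters only when one of the modules is real.

Several of the ideas have earlier sources. Diagonal entries of $R$-matrices were used in \cite{FR,FM,HZ}, and the related Baxter polynomials were compared with denominators in \cite{GW}. The passage to large tensor powers in (c) resembles the saturation of tropical $F$-polynomials in \cite{Fei}. The folding of $q$-characters is studied by Negu\c{t} and Wang \cite{NW}, and our proof of (b) is close in spirit to the shuffle algebra approach. For tensor products of fundamental modules, the analogue of (a) is a theorem of Fujita and Hernandez \cite{FH}. From them, and through them from Grojnowski, we take the use of the hard Lefschetz theorem in the Fundamental Example of \cite{BL}. Fujita \cite{Fuj24} used hyperbolic localization and a Fourier transform to compute pole orders in the level-one subcategory. We use a partial Fourier transform, which applies to any pair of simple modules.

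Section 1 fixes notation. Section 2 proves (d), and Section 3 proves (b). Section 4 proves (c) and then (a). The appendix tabulates the results.

\section{Quantum affine algebras and $R$-matrices}

\subsection{Drinfeld generators}
Let $\g$ be of type $X^{(r)}$. Let $I$ be the set of nodes of the finite diagram $X$, let $(b_{ij})=(d_ic_{ij})$ be its symmetrized Cartan matrix with $\min d_i=1$, and put $q_i=q^{d_i}$. Let $\sigma$ be the diagram automorphism of order $r$, and $\omega$ a primitive $r$th root of unity. We choose the affine node $0$ to have coefficient $1$ in the null root. The coproduct is
\[
\Delta(e_i)=e_i\otimes1+K_i\otimes e_i,\qquad \Delta(f_i)=f_i\otimes K_i^{-1}+1\otimes f_i .
\]
This is the coproduct of \cite{Oh}, written in the generators $e_iK_i$ and $K_i^{-1}f_i$.

We use the Drinfeld presentation at level zero \cite{Beck,Dam15,Her}. It has generators $x^\pm_{i,s}$, $h_{i,s}$, $K_i^{\pm1}$ for $i\in I$, with $x^\pm_{\sigma i,s}=\omega^sx^\pm_{i,s}$ and $h_{\sigma i,s}=\omega^sh_{i,s}$. The $x^\pm_{i,0}$ are Chevalley generators of the finite type subalgebra $U_q(\g_0)$. There is a triangular decomposition $U=U^-U^0U^+$. Put
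\[
\phi_i^\pm(w)=K_i^{\pm1}\exp\Big(\pm(q_i-q_i^{-1})\sum_{s>0}h_{i,\pm s}w^{\mp s}\Big).
\]
For a Laurent polynomial $f=\sum f_sw^s$, let $x_i^\pm(f)=\sum f_sx^\pm_{i,s}$, and let $H_i(f)$ be the constant term of $f\cdot(\phi_i^+-\phi_i^-)$. With non-zero constants $\kappa_i$, we have
\begin{align}
[x_i^+(f),x_j^-(f')]&=\kappa_i\sum_{s\in\Z/r,\ \sigma^si=j}H_i\big(f(w)f'(\omega^sw)\big),\label{eq:comm}\\
\phi_i^\pm(w)\,x_j^-(f)&=x_j^-\big(G_{ij}(w,\cdot)f\big)\,\phi_i^\pm(w),\label{eq:exch}
\end{align}
and the analogue of \eqref{eq:exch} for $x_j^+$ with $G_{ij}^{-1}$. Here
\[
G_{ij}(w,y)=\prod_{s\in\Z/r}g_{i,\sigma^sj}(w,\omega^sy),\qquad
g_{ij}(w,y)=\frac{w-q^{b_{ij}}y}{q^{b_{ij}}w-y},
\]
expanded in $w^{\mp1}$.

Grade $U$ by the root lattice of $\g_0$. Let $U_{>0}$ and $U_{<0}$ be the sums of the components of strictly positive and strictly negative weights. By \cite[\S7]{Dam98} and \cite[\S7.1]{Dam00},
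\begin{equation}\label{eq:Dh}
\Delta(h_{i,s})\in h_{i,s}\otimes1+1\otimes h_{i,s}+U_{<0}\otimes U_{>0}.
\end{equation}
Each $x^\pm_{i,s}$ is a multiple of an iterated commutator of $x^\pm_{i,0}$ with elements $h_{i,s'}$. Therefore
\begin{equation}\label{eq:Dx}
\Delta(x^+_{i,s})\in x^+_{i,s}\otimes1+U\otimes U_{>0},\qquad
\Delta(x^-_{i,s})\in1\otimes x^-_{i,s}+U_{<0}\otimes U .
\end{equation}

\subsection{$q$-characters}
We follow \cite{FR,FM,Her}. The variables $Y_{i,c}$, for $i\in I$ and $c\in\ko^\times$, are subject to $Y_{i,c}=Y_{\sigma i,\omega c}$. A monomial $m$ encodes the generalized eigenvalues
\[
\Psi_i^m(w)=\prod_{b\in\ko^\times}\Big(\frac{q_iw-b}{w-q_ib}\Big)^{u_{i,b}(m)}
\]
of the $\phi_i^\pm(w)$. Thus $\langle A_{i,c},m\rangle$ is the order of vanishing of $\Psi_i^m$ at $w=c$. The monomial $A_{j,c}=A_{\sigma j,\omega c}$ encodes the functions $G_{ij}(w,c)^{-1}$, and the distinct $A_{j,c}$ are multiplicatively independent.

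The simple modules are the $L(m)$ with $m$ dominant. We write $v_M$ for a highest weight vector of a simple module $M$. By the triangular decomposition, a vector of $M$ killed by all $x^+_{i,s}$ is a multiple of $v_M$.

\subsection{Normalized $R$-matrices}
The twist $N_z$ multiplies $x^\pm_{i,s}$ and $h_{i,s}$ by $z^s$. For simple $M$ and $N$, the module $M\otimes N_z$ is simple over $\ko(z)$, and there is a unique isomorphism
\[
\Rn_{M,N}(z)\colon M\otimes N_z\to N_z\otimes M,\qquad v_M\otimes v_N\mapsto v_N\otimes v_M,
\]
over $\ko(z)$ \cite{AK,Kas}. Its pole order at $z=1$ is $\oo(M,N)$. Its leading coefficient there is a non-zero homomorphism $\mathbf r_{M,N}\colon M\otimes N\to N\otimes M$.

\begin{lemma}[{\cite[\S3]{KKKO}}]\label{lem:KKKO}
\begin{enumerate}
\item[(i)] All tensor powers of a real simple module are simple.
\item[(ii)] Let $M_2$ be simple. If $\alpha\colon L\to M_1\otimes M_2$ and $\beta\colon M_2\otimes M_3\to L'$ are non-zero homomorphisms, then $(1\otimes\beta)(\alpha\otimes1)\neq0$. The same holds with the order of the tensor factors reversed.
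\end{enumerate}
\end{lemma}

\section{The diagonal entry of the $R$-matrix}

\subsection{A spanning set}
Let $M$ be simple. By \eqref{eq:exch}, commutation with $h_{i,r}$ or $h_{i,-r}$ multiplies the argument of $x_i^\pm(f)$ by a non-zero multiple of $w^r$ or $w^{-r}$. Since $\dim M<\infty$, there is a non-zero $p\in\ko[w^r]$ with $x_i^\pm(pf)=0$ on $M$ for all $i$ and $f$.

Hence $x_i^\pm(f)$ is defined on $M$ for every rational function $f$ regular at the non-zero roots of $p$. It is also defined for $f\in\ko[[w-c]]$, $c\in\ko^\times$, which we extend by zero at the other points.

A \emph{letter} is an element of $I\times\ko^\times$. For a word $\bx=(x_1,\dots,x_n)$ with letters $x_l=(i_l,c_l)$, put $\cO_\bx=\ko[[w_1-c_1,\dots,w_n-c_n]]$. Define a linear map $\cO_\bx\to M$, $f\mapsto[f]$, which kills a power of the maximal ideal, by
\[
[f_1(w_1)\cdots f_n(w_n)]=x^-_{i_1}(f_1)\cdots x^-_{i_n}(f_n)\,v_M .
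\]
The images of these maps span $M$. By \eqref{eq:exch}, the $\phi_i^\pm(w)$ act as expansions of one rational function $\phi_i(w)$, and
\begin{equation}\label{eq:phi}
\phi_i(w)[f]=\Big[\Psi_i^{m_M}(w)\prod_lG_{i,i_l}(w,w_l)\cdot f\Big].
\end{equation}
In particular, $[f]$ has $\ell$-weight $m_M\prod_lA_{i_l,c_l}^{-1}$.

\subsection{The operator $T$}
Let $N$ be another simple module. Define $\iota\colon M\to M\otimes N_z$ by $\iota(y)=y\otimes v_N$. Let $\pi\colon N_z\otimes M\to M$ take the coefficient of $v_N$ in the weight decomposition of $N$. Put
\[
T(z)=T_{M,N}(z)=\pi\circ\Rn_{M,N}(z)\circ\iota .
\]
By \eqref{eq:Dh} and \eqref{eq:Dx},
\begin{equation}\label{eq:equiv}
x^+_{i,s}\,\iota=\iota\,x^+_{i,s},\qquad
\phi_i^\pm(w)\,\iota=\Psi_i^{m_N}(w/z)\,\iota\,\phi_i^\pm(w),\qquad
\pi\,x^-_{i,s}=x^-_{i,s}\,\pi .
\end{equation}

\begin{proposition}\label{prop:T}
For $f\in\cO_\bx$,
\[
T(z)[f]=\Big[\prod_l\Psi_{i_l}^{m_N}(w_l/z)^{-1}\cdot f\Big].
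\]
\end{proposition}

\begin{proof}
We work over $\ko(z)$. Write $\Psi_j^{m_N}(w/z)=a(w)/b(w)$ with coprime polynomials $a,b$. For a Laurent polynomial $f'$, put
\[
Z=x_j^-(bf')\,\iota-\iota\,x_j^-(af').
\]
We claim that $Z=0$.

If $\sigma^si=j$, then $\Psi_j^{m_N}(\omega^sw)=\Psi_i^{m_N}(w)$. The middle identity of \eqref{eq:equiv} therefore gives
\[
H_i\big(f(w)\,(bf')(\omega^sw)\big)\,\iota=\iota\,H_i\big(f(w)\,(af')(\omega^sw)\big)
\]
for every Laurent polynomial $f$. Together with \eqref{eq:comm} and the first identity of \eqref{eq:equiv}, this yields $x_i^+(f)Z=Zx_i^+(f)$.

Let $y\in M$ be a weight vector, and suppose that $Z$ kills all vectors of higher weight. Then $Zy$ is killed by every $x_i^+(f)$, and its weight is below the highest weight of $M\otimes N_z$. That module is simple, so $Zy=0$. The claim follows by descending induction on the weight.

Applying $\pi\Rn_{M,N}(z)$ gives $T\,x_j^-(af')=x_j^-(bf')\,T$. The roots of $a$ are non-zero multiples of $z$, so $a$ is coprime to $p$. Hence $T\,x_j^-(f)=x_j^-(fb/a)\,T$ for all $f$. Since $Tv_M=v_M$, the formula follows.
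\end{proof}

\begin{lemma}\label{lem:gen}
At $z=1$, we have $U^-\iota(M)=M\otimes N$, and $\pi(S)\ne0$ for every non-zero submodule $S\subset N\otimes M$.
\end{lemma}

\begin{proof}
Put $S'=U^-\iota(M)$. Let $y\in M_\mu$, and suppose that $M_\nu\otimes N\subset S'$ for all $\nu<\mu$. The space $\{y'\in N: y\otimes y'\in S'\}$ contains $v_N$, and it is $U^-$-stable by \eqref{eq:Dx}. So it equals $N$. The first assertion follows by induction on $\mu$.

Take $0\neq y\in S$ and write $y=\sum_\mu y_\mu$ with $y_\mu\in N\otimes M_\mu$. Choose $\mu$ minimal with $y_\mu\ne0$. Since $N$ is simple, some product $X$ of elements $x^+_{i,s}$ satisfies $\pi((X\otimes1)y_\mu)\neq0$. By \eqref{eq:Dx} and minimality, $(X\otimes1)y_\mu$ is the component of $Xy$ in $N\otimes M_\mu$. Hence $\pi(Xy)\ne0$.
\end{proof}

\begin{theorem}\label{thm:diag}
Let $M$ and $N$ be simple modules of any affine type.
\begin{enumerate}
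\item[(i)] The operators $\Rn_{M,N}(z)$ and $T_{M,N}(z)$ have the same pole order at every point of $\ko^\times$. Thus $d_{M,N}(z)$ is the denominator of the operator in Proposition \ref{prop:T}.
\item[(ii)] $T_{M,N}(z)$ preserves each $\ell$-weight space of $M$. On the space of $\ell$-weight $m$ it has a single eigenvalue, whose pole order at $z=1$ is $\langle m_M/m,m_N\rangle$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (i), after twisting $N$ it suffices to treat $z=1$. We must show that $\pi\,\mathbf r_{M,N}\,\iota\neq0$. If it were zero, then \eqref{eq:equiv} and Lemma \ref{lem:gen} would give
\[
\pi(\operatorname{Im}\mathbf r_{M,N})=\pi\,\mathbf r_{M,N}\,U^-\iota(M)=U^-\,\pi\,\mathbf r_{M,N}\,\iota(M)=0 .
\]
This contradicts the second assertion of Lemma \ref{lem:gen}.

For (ii), Proposition \ref{prop:T} shows that $T(z)-\prod_l\Psi_{i_l}^{m_N}(c_l/z)^{-1}$ is nilpotent on the image of $\cO_\bx$. The scalar here depends only on $\prod_lA_{i_l,c_l}=m_M/m$, and it has the stated pole order.
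\end{proof}

In particular, $\oo(M,N_a)=0$ unless $a=q_ic/b$, where $Y_{i,b}$ divides $m_N$ and $A_{i,c}$ occurs in $m_M/m_M^-$. So only finitely many $a$ need to be examined.

\begin{remark}\label{rem:mirror}
There is a mirror statement. Let $v^-_M$ and $v_N^-$ be lowest weight vectors. Use $\iota(y)=v_M^-\otimes y$, and let $\pi\colon N_z\otimes M\to N_z$ take the coefficient of $v_M^-$. Then \eqref{eq:equiv} holds with $x^+$ and $x^-$ exchanged and with $\Psi_i^{m_M^-}(w)$ in the middle identity. The two halves of \eqref{eq:Dx} are exchanged as well. By $U_q(\g_0)$-linearity, $\Rn_{M,N}(z)$ sends $v_M^-\otimes v_N^-$ to a non-zero constant multiple of $v_N^-\otimes v_M^-$.

The proofs above therefore apply, with lowest weights in place of highest ones. They show that $d_{M,N}(z)$ is the denominator of the operator $T^-(z)$ on $N$ determined by
\[
T^-v_N^-=v_N^-,\qquad T^-x_i^+(f)=x_i^+\big(f(w)/\Psi_i^{m_M^-}(zw)\big)\,T^- .
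\]
Its eigenvalue on the $\ell$-weight $m$ has pole order $\langle m/m_N^-,m_M^-\rangle$ at $z=1$.
\end{remark}

\section{Twisted and untwisted types}

In this section $r>1$, and we compare the types $X^{(r)}$ and $X^{(1)}$. Objects of twisted type carry a superscript $\sigma$.

Choose a set $P\subset\ko^\times$ of representatives of $\ko^\times/\langle\omega\rangle$ with $qP=P$. This is possible because $q^\Z\cap\langle\omega\rangle=\{1\}$. Each twisted variable equals $Y_{i,c}$ for a unique $(i,c)\in I\times P$. So each simple module of type $X^{(r)}$ is $L^\sigma(m)$ for a unique dominant monomial $m$ in the $Y_{i,c}$ with $c\in P$. The same monomial defines a simple module $L(m)$ of type $X^{(1)}$.

\begin{theorem}\label{thm:fold}
For dominant monomials $m,m'$ with spectral parameters in $P$,
\[
\oo\big(L^\sigma(m),L^\sigma(m')\big)=\oo\big(L(m),L(m')\big).
\]
\end{theorem}

\begin{proof}
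We use only words with letters in $I\times P$, and put $\cO=\bigoplus_\bx\cO_\bx$. The map $\cO\to L^\sigma(m)$ is onto by the choice of $P$. The map $\cO\to L(m)$ is onto because $\chi_q(L(m))$ involves only the $A_{i,c}$ with $c\in P$ \cite{FM}. Let $\cK^\sigma$ and $\cK$ be the kernels. By \eqref{eq:phi}, both are graded by the \emph{content} of a word, that is, by its multiset of letters.

\emph{Step 1: symmetric functions.}
Fix a content. Let $\Lambda$ be the ring of power series in the corresponding variables that are symmetric in the variables attached to equal letters. It acts on each $\cO_\bx$ of that content.

By \eqref{eq:phi}, $h_{i,s}$ acts on the corresponding part of $L(m)$ as a constant minus
\[
\frac1s\sum_j[sc_{ij}]_q\,p_{j,s},\qquad p_{j,s}=\sum_{l:\,i_l=j}w_l^s .
\]
The matrix $([sc_{ij}]_q)$ is invertible, and the $p_{j,s}$ generate a dense subring of $\Lambda$. Hence $\cK$ is $\Lambda$-stable.

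\emph{Step 2: a recursion for the kernels.}
For a letter $x=(j,c)$, $e\in\ko[[w-c]]$ and $f\in\cO_\bx$, put
\[
D_{x,e}f=\sum_{k:\,x_k=x}\ \Res_{w_k=c}\ e(w_k)\,f\,\Psi_j^m(w_k)\prod_{l>k}g_{j,i_l}(w_k,w_l)\,\frac{dw_k}{w_k}.
\]
The integrand is first expanded in the $w_l-c_l$ for $l\ne k$. The $k$th term lies in $\cO_{\bx\setminus k}$, where $\bx\setminus k$ omits the $k$th letter. Define $D^\sigma_{x,e}$ in the same way, using the twisted highest $\ell$-weight and the functions $G_{ij}$.

By \eqref{eq:comm} and \eqref{eq:phi}, $x_j^+(e)[f]$ is a fixed non-zero multiple of $[D_{x,e}f]$ in $L(m)$, and of $[D^\sigma_{x,e}f]$ in $L^\sigma(m)$. In the twisted case, only the term $s=0$ of \eqref{eq:comm} contributes, because all letters lie in $I\times P$. So, for non-empty content,
\begin{equation}\label{eq:rec}
f\in\cK\iff D_{x,e}f\in\cK\ \text{ for all }x,e,
\end{equation}
and likewise for $\cK^\sigma$ and $D^\sigma$.

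\emph{Step 3: a change of gauge.}
The twisted highest $\ell$-weight is $\Psi_j^m\beta_j^m$, and $G_{ij}=g_{ij}\gamma_{ij}$, where
\[
\beta^m_j(w)=\prod_{s\ne0}\Psi^m_{\sigma^sj}(\omega^sw),\qquad
\gamma_{ij}(w,y)=\prod_{s\neq0}g_{i,\sigma^sj}(w,\omega^sy).
\]
These functions are regular and non-zero on $P$ and on $P\times P$. From $g_{ij}(w,y)g_{ji}(y,w)=1$ and $g_{ij}(w,-w)=1$ we get
\[
\gamma_{ij}(w,y)\gamma_{ji}(y,w)=1,\qquad\gamma_{ii}(w,w)=1 .
\]

Order the letters totally. For $x=(i,c)$ and $x'=(j,c')$, let $\theta_{xx'}\in\ko[[w-c,y-c']]$ be $\gamma_{ij}$, $1+\gamma_{ij}$ or $1$, according as $x<x'$, $x=x'$ or $x>x'$. Each $\theta_{xx'}$ is a unit, and $\gamma_{ij}(w,y)=\theta_{xx'}(w,y)/\theta_{x'x}(y,w)$. Let $\Theta$ act on $\cO_\bx$ as multiplication by the unit
\[
\Theta_\bx=\prod_l\beta^m_{i_l}(w_l)\prod_{k<l}\theta_{x_kx_l}(w_k,w_l).
\]
For each position $k$,
\[
\Theta_\bx=\Theta_{\bx\setminus k}\cdot\beta^m_{i_k}(w_k)\prod_{l>k}\gamma_{i_ki_l}(w_k,w_l)\cdot S(w_k),
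\qquad S(w)=\prod_{l\neq k}\theta_{x_lx_k}(w_l,w).
\]
The series $S$ is a unit of $\Lambda[[w-c_k]]$, where $\Lambda$ refers to the content of $\bx\setminus k$. It depends only on that content and on the letter $x_k$. Extending $D_{x,e}$ to be $\Lambda$-linear in $e$, we obtain
\begin{equation}\label{eq:gauge}
\Theta\,D^\sigma_{x,e}f=D_{x,e/S}(\Theta f).
\end{equation}

We claim that $\Theta\cK^\sigma=\cK$, and argue by induction on the length of the content. For the empty content both kernels are zero. Otherwise, by \eqref{eq:rec}, the induction hypothesis and \eqref{eq:gauge}, we have $f\in\cK^\sigma$ if and only if $D_{x,e/S}(\Theta f)\in\cK$ for all $x$ and all $e\in\ko[[w-c]]$.

In each content, $\cK$ is $\Lambda$-stable and contains a power of the maximal ideal of each $\cO_\bx$. Since $S$ is a unit, the last condition is equivalent to $D_{x,e}(\Theta f)\in\cK$ for all $e\in\Lambda[[w-c]]$. By \eqref{eq:rec}, this means $\Theta f\in\cK$. The claim is proved.

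\emph{Step 4: comparison of the diagonal entries.}
Thus $\Theta$ induces a linear isomorphism $L^\sigma(m)\to L(m)$. By Proposition \ref{prop:T}, it carries $T^\sigma(z)$ to $T(z)$ times the operator of multiplication by $\prod_l\beta^{m'}_{i_l}(w_l/z)^{-1}$. This factor is a unit of $\Lambda[[z-1]]$, so the two operators have the same pole order at $z=1$. Theorem \ref{thm:diag} finishes the proof.
\end{proof}

\begin{corollary}\label{cor:fold}
Suppose that all spectral parameters of $m$ and $m'$ lie in $q^\Z$, and let $\sigma$ act on monomials by $Y_{i,c}\mapsto Y_{\sigma i,c}$. Then, up to a constant,
\[
d_{L^\sigma(m),L^\sigma(m')}(z)=\prod_{s\in\Z/r}d_{L(m),L(\sigma^sm')}(\omega^sz).
\]
\end{corollary}

\begin{proof}
Take $P\supset q^\Z$. Given $a\in\ko^\times$, choose $s$ with $\omega^sa\in P$. Then $L^\sigma(m')_a$ corresponds to $L(\sigma^sm')_{\omega^sa}$, and Theorem \ref{thm:fold} applies. The other factors do not vanish at $a$, since the untwisted denominators have their zeros in $q^\Z$ by Theorem \ref{thm:diag}.
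\end{proof}

For fundamental modules this gives the twisted formulas of \cite{Oh}, up to the normalization of spectral parameters. For example, the denominators of type $A^{(1)}_{2n-1}$ yield
\[
d_{k,l}(z)=\prod_{s=1}^{\min(k,l)}(z-q^{|k-l|+2s})(z+q^{2n-k-l+2s})\qquad\text{in type }A^{(2)}_{2n-1}.
\]

\section{The computation of denominators between simple modules}

\subsection{Real modules}

\begin{theorem}\label{thm:real}
Let $M$ and $N$ be simple modules of any affine type.
\begin{enumerate}
\item[(i)] We have $F(M,N)=\lim_{n\to\infty}\frac1n\,\oo(M,L(m_N^n))\le\oo(M,N)$.
\item[(ii)] If $N$ is real, then $\oo(M,N)=F(M,N)$.
\item[(iii)] If $M$ is real, then $\oo(M,N)=\max_{m\in\chi_q(N)}\langle m/m_N^-,m_M^-\rangle$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Put $T=T_{M,N}(z)$. Proposition \ref{prop:T} gives $T_{M,L(m_N^n)}=T^n$. By Theorem \ref{thm:diag}, $\oo(M,L(m_N^n))$ is the pole order of $T^n$.

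On an $\ell$-weight space, write $T=\lambda(z)(1+X(z))$ with $X$ nilpotent. Then
\[
T^n=\lambda^n\sum_{j<\dim M}\binom njX^j .
\]
The pole order of a matrix is at least that of each eigenvalue. Hence there is a constant $C$, independent of $n$, with
\[
nF(M,N)\le\oo(M,L(m_N^n))\le nF(M,N)+C .
\]
This proves (i).

(ii) By Lemma \ref{lem:KKKO}(i), $L(m_N^n)=N^{\otimes n}$. The normalized $R$-matrix of $(M,N^{\otimes n})$ is the composite of $n$ copies of $\Rn_{M,N}(z)$. The composite of their leading coefficients is non-zero, by induction on $n$ and Lemma \ref{lem:KKKO}(ii) with $M_2=M$. Thus $\oo(M,L(m_N^n))=n\,\oo(M,N)$, and (i) applies.

(iii) Repeat the argument for $M^{\otimes n}$, using the operator $T^-$ of Remark \ref{rem:mirror}.
\end{proof}

\subsection{General framework}
For two non-real modules we use geometry. Let $\TT=\C^\times$ act on a vector space $E=E_0\oplus E_+\oplus E_-$ with weights $0,1,-1$, and write $H^*_\TT(\mathrm{pt})=\C[\hbar]$ with $\deg\hbar=2$. Denote the inclusions by
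\[
a_\pm\colon E_0\oplus E_\pm\to E,\qquad i_\pm\colon E_0\to E_0\oplus E_\pm,\qquad i\colon E_0\to E .
\]
The hyperbolic localizations of a $\TT$-equivariant constructible complex $\cF$ on $E$ are $\Phi_\pm\cF=i_\pm^*a_\pm^!\cF$. By the localization theorem, the natural maps $\Phi_\pm\cF\to i^*\cF$ become isomorphisms after inverting $\hbar$. They give a natural isomorphism
\[
\rho\colon\Phi_+\cF[\hbar^{-1}]\longrightarrow\Phi_-\cF[\hbar^{-1}] .
\]

For an equivariant complex $K$ on $E_0$, let $K^\TT$ be its direct image under $E_0\times B\TT\to E_0$. Let $\delta_0$ be the skyscraper sheaf at the origin, and put
\[
\mathsf m(K)=\bigoplus_n\Hom\big(\delta_0,{}^pH^n(K^\TT)\big).
\]
This is a graded $\C[\hbar]$-module, functorial in $K$. Call $K$ \emph{semisimple} if it is a direct sum of shifted simple perverse sheaves. In that case $\mathsf m(K)$ is free, with one generator of degree $n$ for each summand $\delta_0[-n]$. Moreover, the natural map
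\begin{equation}\label{eq:surj}
H^*_\TT(0^!K)=\bigoplus_n\Hom(\delta_0,K^\TT[n])\longrightarrow\mathsf m(K)
\end{equation}
is then surjective.

We use the following theorem of Mochizuki \cite{Moc}. For a projective morphism $\bar p$ of smooth varieties and a semisimple algebraic holonomic $D$-module $\bar\cG$, possibly irregular, the cohomology modules of $\bar p_*\bar\cG$ are semisimple and satisfy the relative hard Lefschetz theorem.

\begin{proposition}\label{prop:HL}
Let $\cF$ be a simple $\TT$-equivariant perverse sheaf on $E$ such that $\Phi_+\cF$ and $\Phi_-\cF$ are semisimple. Then there are homogeneous bases $(a_s)$ of $\mathsf m(\Phi_+\cF)$ and $(b_s)$ of $\mathsf m(\Phi_-\cF)$ with
\[
\rho(a_s)=\hbar^{\deg a_s}\,b_s .
\]
\end{proposition}

\begin{proof}
Put $e=\dim E_-$, $A=\mathsf m(\Phi_+\cF)$ and $B=\mathsf m(\Phi_-\cF)$. Regard $\cF$ as a $D$-module, and let $\cG$ be its Fourier--Laplace transform along $E_-$. This is a simple $\TT$-equivariant holonomic $D$-module on $E'=E_0\oplus E_+\oplus E_-^*$. The torus acts on $E_+\oplus E_-^*$ with weight $1$.

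Let $i'\colon E_0\to E'$ be the inclusion and $p_-\colon E_0\oplus E_-\to E_0$ the projection. Restricting a Fourier transform to the zero section integrates along the fibres. With base change, the contraction lemma and Braden's theorem \cite{Bra,DG}, this gives
\[
i'^*\cG\simeq p_{-!}a_-^*\cF[e]\simeq\Phi_+\cF[e],\qquad
i'^!\cG\simeq p_{-*}a_-^!\cF[-e]\simeq\Phi_-\cF[-e].
\]
These isomorphisms are natural for arbitrary equivariant constructible complexes $\cF$. So the canonical map $i'^!\cG\to i'^*\cG$ is a natural transformation
\[
\gamma\colon\Phi_-[-e]\to\Phi_+[e] .
\]

For complexes supported on $E_0$, the map $\rho$ is the identity and $\gamma$ is the Euler class of $E_-^*$, namely $\pm\hbar^e$. The morphism $\cF\to i_*i^*\cF$ induces isomorphisms on $\Phi_\pm[\hbar^{-1}]$. By naturality, $\gamma=\pm\hbar^e\rho^{-1}$ for every $\cF$. In particular, $\gamma$ is injective on $B$, and $\hbar^e\rho^{-1}(B)\subset A$.

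Adding a line to $E_-$ and extending $\cF$ by zero increases $e$ by one, and changes none of $A$, $B$, $\rho$. So we may assume that $\hbar^e\rho^{-1}(B)\subset\hbar A$.

On $E'\setminus E_0$, the module $\cG$ is the pull-back of $\bar\cG[1]$, where $\bar\cG$ is a simple or zero holonomic module on $E_0\times\mathbb P(E_+\oplus E_-^*)$. Let $\bar p$ be the projection to $E_0$. The contraction lemma gives a distinguished triangle
\[
(i'^!\cG)^\TT\longrightarrow(i'^*\cG)^\TT\longrightarrow\bar p_*\bar\cG[1]\longrightarrow,
\]
where $\hbar$ acts on the third term as the hyperplane class, up to sign. The cohomology modules of all three terms are semisimple. Hence the long exact sequence stays exact after applying $\Hom(\delta_0,-)$, and
\[
A[e]/\gamma(B[-e])\simeq\bigoplus_n\Hom\big(\delta_0,{}^pH^{n+1}(\bar p_*\bar\cG)\big).
\]
By the hard Lefschetz theorem, the right-hand side is a direct sum of modules $\C[\hbar]/(\hbar^n)$, each generated in degree $-n$.

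Choose a homogeneous basis $(a_s)$ of $A$ and integers $n_s\geq1$ such that the $\hbar^{n_s}a_s$ form a basis of $\hbar^e\rho^{-1}(B)$. The decomposition of the quotient into graded cyclic modules is unique up to isomorphism. So $a_s$ has degree $-n_s$ in $A[e]$, that is, $\deg a_s=e-n_s$ in $A$. The elements $b_s=\hbar^{n_s-e}\rho(a_s)$ form the required basis of $B$.
\end{proof}

\subsection{Simply-laced types}
Let $\g$ be of type $A_n^{(1)}$, $D_n^{(1)}$ or $E^{(1)}_{6,7,8}$. Write Nakajima's $(q,t)$-character of a simple module as
\[
\chi_{q,t}(M)=\sum_ma^M_m(t)\,m,
\]
normalized by $a^M_{m_M}=1$ and $a^M_m(t)=a^M_m(t^{-1})$ \cite{Nak04,Nak11}. It specializes to $\chi_q(M)$ at $t=1$. For simple $M$ and $N$, put
\begin{gather*}
\varepsilon(m,m')=\langle m_M/m,\ m'\rangle-\langle m_N/m',\ m_M\rangle,\\
\chi_{q,t}(M)*\chi_{q,t}(N)=\sum_{m,m'}t^{\varepsilon(m,m')}a^M_m(t)\,a^N_{m'}(t)\,mm'=\sum_Lc_L(t)\,\chi_{q,t}(L).
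\end{gather*}
This is the product in the quantum Grothendieck ring, divided by the power of $t$ that makes $c_{L(m_Mm_N)}=1$. Write $c_L(t)=\sum_kc_{L,k}t^k$.

\begin{theorem}\label{thm:ADE}
Let $M$ and $N$ be any simple modules. Over $\ko[[z-1]]$, there are bases of $M\otimes N_z$ and $N_z\otimes M$ in which $\Rn_{M,N}(z)$ is diagonal, with the entry $(z-1)^{-k}$ occurring $\sum_Lc_{L,k}\dim L$ times. In particular,
\[
\oo(M,N)=\max\{k: c_{L,k}\ne0\text{ for some }L\}.
\]
\end{theorem}

We first state the facts on graded quiver varieties that the proof needs. Fix a field isomorphism $\ko\simeq\C$. Let $W'$ and $W''$ be the $I\times\C^\times$-graded spaces whose dimension vectors are the exponents of $m_M$ and $m_N$. Let $\TT$ act on $W=W'\oplus W''$ by scaling $W''$.

For a dimension vector $V$, let $\cA_V$ be the direct image of the constant perverse sheaf under the projective morphism $\fM^\bullet(V,W)\to\fM^\bullet_0(W)$. Put $\cA=\bigoplus_V\cA_V$. Define $\cA'_{V'}$ and $\cA''_{V''}$ in the same way for $W'$ and $W''$.

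The matrix coefficients of paths from $W$ to $W$ embed $\fM_0^\bullet(W)$ in a $\TT$-module $E$ with weights $0,\pm1$. Its intersection with $E_0$ is $\fM^\bullet_0(W')\times\fM^\bullet_0(W'')$.

\begin{enumerate}
\item[(Q1)] (\cite[\S14]{Nak01a}, \cite[\S8]{Nak04}, \cite[\S3]{Nak11}.) We have $\cA_V\simeq\bigoplus_L\IC_L\otimes L_V$. Here $L$ runs over the simple constituents of the standard module of $W$, and the $\IC_L$ are distinct simple perverse sheaves. The graded vector space $L_V$ has Poincar\'e polynomial $a^L_{m_Mm_NA^{-V}}(t)$. Also $\cA_0=\delta_0=\IC_{L(m_Mm_N)}$. The same statements hold for $W'$ and $W''$.

\item[(Q2)] (\cite[\S4]{VV}, with \cite{Bra}.) We have
\[
\Phi_\pm\cA_V\simeq\bigoplus_{V'+V''=V}\cA'_{V'}\boxtimes\cA''_{V''}\,\big[\pm\eta\,\varepsilon(m_MA^{-V'},m_NA^{-V''})\big].
\]
The shift is the difference of the ranks of the attracting and repelling normal bundles of a fixed component. The sign $\eta=\pm1$ depends only on conventions, and not on $W'$ or $W''$.

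\item[(Q3)] (\cite[Theorem 6.12]{Nak01b}; for the completed form see \cite{Fuj22,Fuj24,FH}.) There is an algebra homomorphism from $U$ to the completion of $\Ext^*_\TT(\cA,\cA)$. Let $\widetilde M$ and $\widetilde N$ be the standard modules with simple quotients $M$ and $N$. After inverting the action of $\TT$ if necessary, the $\hbar$-adic completions of $H^*_\TT(0^!\Phi_+\cA)$ and $H^*_\TT(0^!\Phi_-\cA)$ are isomorphic to
\[
\widetilde M\otimes\widetilde N_z\qquad\text{and}\qquad\widetilde N_z\otimes\widetilde M
\]
over $\C[[\hbar]]=\C[[z-1]]$. The summand $V=0$ is the highest weight space.
\end{enumerate}
The decompositions in (Q1) and (Q2) hold $\TT$-equivariantly, since the complexes involved are pure.

\begin{proof}[Proof of Theorem \ref{thm:ADE}]
\emph{Step 1: the two lattices.}
Let $Q_\pm$ be the completion of $\mathsf m(\Phi_\pm\cA)$. By (Q1) and (Q2), it is free of rank $\dim M\cdot\dim N$ over $\C[[\hbar]]$. The surjection \eqref{eq:surj} is natural, so it commutes with $\Ext^*_\TT(\cA,\cA)$. By (Q3), $Q_+$ is therefore a quotient $U$-module of $\widetilde M\otimes\widetilde N_z$ in which the highest weight space survives.

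Over $\C((\hbar))$, the simple module $M\otimes N_z$ is the only composition factor of $\widetilde M\otimes\widetilde N_z$ containing the highest weight, and it occurs once. Comparing dimensions gives $Q_+[\hbar^{-1}]\simeq M\otimes N_z$. By multiplicity one, the surjections from $\widetilde M\otimes\widetilde N_z$ onto $Q_+$ and onto $M\otimes N_z$ have the same kernel after inverting $\hbar$. Both targets are torsion-free, so the kernels agree over $\C[[\hbar]]$. Hence
\[
Q_+\simeq M\otimes N_z,\qquad\text{and similarly}\qquad Q_-\simeq N_z\otimes M .
\]

The map $\rho$ is natural, hence $U$-linear. It is the identity on the summand $V=0$, because $\cA_0=\delta_0$. So $\rho$ equals $\Rn_{M,N}(z)$ up to a unit of $\C[[\hbar]]$.

\emph{Step 2: the degrees.}
By (Q1),
\[
\mathsf m(\Phi_\pm\cA)=\bigoplus_{L,V}\mathsf m(\Phi_\pm\IC_L)\otimes L_V,
\]
and $\rho$ respects this decomposition. Each $\Phi_\pm\IC_L$ is semisimple, being a summand of the complex in (Q2) up to a shift.

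Count the summands $\delta_0[k]$ of $\Phi_+\cA_V$ for every $V$, once by (Q1) and once by (Q2). Let $n_{L,k}$ be the number of generators of $\mathsf m(\Phi_+\IC_L)$ in degree $-k$. The Poincar\'e polynomials in (Q1) are invariant under $t\mapsto t^{-1}$, so the two counts give
\[
\sum_L\Big(\sum_kn_{L,k}\,t^{\eta k}\Big)\chi_{q,t}(L)=\chi_{q,t}(M)*\chi_{q,t}(N).
\]
The $\chi_{q,t}(L)$ are linearly independent. Thus $\mathsf m(\Phi_+\IC_L)$ has exactly $c_{L,k}$ generators in degree $-\eta k$.

Now apply Proposition \ref{prop:HL} to each $\IC_L$. Since $\sum_V\dim L_V=\dim L$, the $R$-matrix is diagonal in suitable bases, with $\hbar^{-\eta k}$ occurring $\sum_Lc_{L,k}\dim L$ times.

\emph{Step 3: the sign.}
Take $M=L(Y_{i,1})$ and $N=L(Y_{i,q^2})$. By the $T$-system \cite{Nak03}, the product has two simple constituents, with highest monomials $m_Mm_N$ and $m_Mm_NA_{i,q}^{-1}$. Their coefficients are $1$ and $t$, because $\varepsilon(m_MA_{i,q}^{-1},m_N)=1$.

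If $\eta=-1$, then Step 2 would give $\oo(M,N)=0$. But Theorem \ref{thm:real}(i) gives $\oo(M,N)\ge\langle A_{i,q},m_N\rangle=1$. Hence $\eta=1$. Finally, $\hbar$ is a unit multiple of $z-1$.
\end{proof}

\begin{remark}
Two questions remain open.
\begin{enumerate}
\item[(1)] We do not know the analogue of Theorem \ref{thm:ADE} in types $B_n^{(1)}$, $C_n^{(1)}$, $F_4^{(1)}$ and $G_2^{(1)}$.
\item[(2)] We do not know whether $\oo(M,N)=F(M,N)$ for all simple modules. By the proof of Theorem \ref{thm:real}, this equality is equivalent to $\oo(M,L(m_N^n))=n\,\oo(M,N)$ for all $n$. When only $M$ is real, our formula uses $\chi_q(N)$, so it does not contain the case of \cite{CFM} in which $M$ is reachable and $N$ is arbitrary.
\end{enumerate}
\end{remark}

\appendix
\section{The table of pole orders}

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|}\hline
Type & Simple modules & $\oo(M,N)$\\ \hline
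$A_n^{(1)},D_n^{(1)},E_{6,7,8}^{(1)}$ & arbitrary & $\max_L\deg c_L(t)$\\ \hline
$A_n^{(2)},D_n^{(2)},E_6^{(2)},D_4^{(3)}$ & arbitrary & $\max_L\deg c_L(t)$ for the untwisted pair\\ \hline
all & $N$ real & $\max_{m\in\chi_q(M)}\langle m_M/m,m_N\rangle$\\ \hline
all & $M$ real & $\max_{m\in\chi_q(N)}\langle m/m_N^-,m_M^-\rangle$\\ \hline
all & arbitrary & pole order of $T_{M,N}(z)$ at $z=1$\\ \hline
\end{tabular}
\end{center}

\end{document}
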